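\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ex}{\mathrm{ex}}

\title{Coloring the cube without monochromatic cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(Q_n,C_k,q)$ be the least number of colors in an edge-coloring of the $n$-cube that puts at least $q$ colors on every $k$-cycle. We prove that $f(Q_n,C_8,2)=\Theta(n^{1/4})$. Consequently the largest $C_8$-free subgraph of $Q_n$ has
$$\Theta(n^{3/4}2^n)$$
edges, which matches an upper bound of Chung from 1992. For $k\equiv 2$ (mod 4) and $k\ge 14$ we show that $C_k$-free subgraphs have at most $n^{1/2+O(1/k)}2^n$ edges. The constant $1/2$ is best possible and replaces the $2/3$ in a theorem of Tomon. We also determine the order of magnitude of $f(Q_n,C_6,q)$ for $q=3,4,5$, and improve the bound of Mubayi and Stading for rainbow 6-cycles.
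\end{abstract}

\section{Introduction}

For a graph $H$ and an integer $q$, let $f(Q_n,H,q)$ be the least number of colors with which the edges of the $n$-dimensional cube $Q_n$ can be colored so that each copy of $H$ sees $q$ or more colors. When $H$ is the cycle $C_k$, both ends of the range $2\le q\le k$ have a long history.

The case $q=k$ asks for rainbow cycles. Faudree, Gy\'arf\'as, Lesniak and Schelp~\cite{FGLS} solved it for $k=4$. Mubayi and Stading~\cite{MS} showed that the answer is $\Theta(n^{k/4})$ when $4$ divides $k$ and $n^{1+o(1)}$ when $k=6$. Intermediate values of $q$ were studied recently by Heath, Schwieder and Zerbib~\cite{HSZ}.

The case $q=2$ forbids monochromatic cycles. It is the Ramsey form of a Tur\'an problem raised by Erd\H os~\cite{Er}: determine $\ex(Q_n,C_k)$, the largest number of edges in a $C_k$-free subgraph of $Q_n$. Looking at the largest color class gives
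\begin{equation}\label{ramsey}
f(Q_n,H,2)\cdot \ex(Q_n,H)\ge n2^{n-1}.
\end{equation}
For $k=4,6,10$ a positive proportion of the edges can be kept \cite{Ch,Cd,GM}, and for all other even $k$ this is impossible. Chung~\cite{Ch} proved that
\begin{equation}\label{chung}
\ex(Q_n,C_k)=O(n^{1/2+2/k}2^n)\qquad\text{for } k\equiv 0 \pmod 4.
\end{equation}
F\"uredi and \"Ozkahya~\cite{FO1,FO2} obtained a power saving for $k\equiv2$ (mod 4), $k\ge14$; see also Conlon~\cite{C1}. Their bound for $k=14$ is $O(n^{6/7}2^n)$. For long cycles Tomon~\cite{T} improved the bound to $O(n^{2/3+\delta}2^n)$, where $\delta\to0$ as $k\to\infty$.

The standard constructions are random. A $k$-cycle uses at most $k/2$ directions, so an edge lies in $O(n^{k/2-1})$ such cycles, and the Lov\'asz Local Lemma gives
\begin{equation}\label{lll}
f(Q_n,C_k,q)=O\big(n^{(k/2-1)/(k-q+1)}\big).
\end{equation}
For $k=8$ this places $\ex(Q_n,C_8)/2^n$ between constant multiples of $n^{4/7}$ and $n^{3/4}$. As far as we know, the order of magnitude of $\ex(Q_n,C_k)$ has not been determined for any $k$ other than $4$, $6$ and $10$. Our first result determines it for $k=8$, to within a factor of two.

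\begin{thm}\label{eight}
As $n\to\infty$,
$$(1-o(1))n^{1/4}\le f(Q_n,C_8,2)\le (2+o(1))n^{1/4}$$
and
$$\left(\tfrac14-o(1)\right)n^{3/4}2^n\le \ex(Q_n,C_8)\le\left(\tfrac12+o(1)\right)n^{3/4}2^n.$$
\end{thm}

Next we show that the two residue classes of $k$ behave alike for long cycles.

\begin{thm}\label{odd}
Fix $k\ge14$ with $k\equiv2$ {\rm (mod 4)}, and let $j=\lfloor (k+2)/8\rfloor$. Then
$$\ex(Q_n,C_k)=O\big(n^{1/2+1/(2j)}2^n\big).$$
\end{thm}

For example, $\ex(Q_n,C_{14})=O(n^{3/4}2^n)$ and $\ex(Q_n,C_{22})=O(n^{2/3}2^n)$. Since $1/(2j)\le 4/(k-2)<5/k$, Theorem~\ref{odd} together with (\ref{ramsey}), (\ref{chung}) and (\ref{lll}) identifies the limiting exponent.

\begin{cor}
For each even $k\ge12$ and all sufficiently large $n$,
$$n^{1/2-5/k}<f(Q_n,C_k,2)<n^{1/2-1/(2k)}.$$
\end{cor}

We do not know whether (\ref{chung}) is sharp for $k\ge12$, but it is sharp for every length if cycles are replaced by theta graphs. Let $\Theta_{\ell,t}$ consist of $t$ internally disjoint paths of length $\ell$ with the same two ends, so that $\Theta_{\ell,2}=C_{2\ell}$.

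\begin{thm}\label{theta}
For every even $\ell\ge4$ there is a $t$ such that
$$f(Q_n,\Theta_{\ell,t},2)=\Theta(n^{1/2-1/\ell})\quad\text{and}\quad \ex(Q_n,\Theta_{\ell,t})=\Theta(n^{1/2+1/\ell}2^n).$$
\end{thm}

The colorings behind Theorem~\ref{eight} also apply to larger $q$. Conder~\cite{Cd} showed that $f(Q_n,C_6,2)\le3$. It is proved in~\cite{HSZ} that $f(Q_n,C_6,3)=o(n^{1/2})$, that $(n-1)^{1/3}<f(Q_n,C_6,4)=o(n^{2/3})$, and that $f(Q_n,C_6,5)>(n-1)^{1/2}$. We settle all three cases.

\begin{thm}\label{six}
For $q\in\{3,4,5\}$ we have $f(Q_n,C_6,q)=\Theta(n^{1/(6-q)})$.
\end{thm}

For $q=6$, Mubayi and Stading color the cube using Behrend's sets~\cite{B} with no three term arithmetic progression. With the densest such sets now known~\cite{EHPS}, their method needs $n2^{(c+o(1))\sqrt{\log_2n}}$ colors, where $c\approx2.667$. We do better using only binary parity checks.

\begin{thm}\label{rainbow}
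For $n\ge3$ we have $f(Q_n,C_6,6)\le 24\,n\,2^{\sqrt{2\log_2n}}$.
\end{thm}

We have not been able to decide the conjecture of~\cite{MS} that $f(Q_n,C_k,k)=n^{\lfloor k/4\rfloor+o(1)}$ for $k\equiv2$ (mod 4), $k\ge10$.

Vertices of $Q_n$ are subsets of $[n]$, and elements of $[n]$ are called directions. We write $v+a$ for the neighbor of $v$ in direction $a$, and also $v-a$ when $a\in v$. For $a\notin v$, the edge $(v,a)$ has \emph{bottom} $v$, \emph{top} $v+a$ and \emph{level} $|v|$.

Most of our colorings are built from a function of the form
\begin{equation}\label{affine}
\phi(v,a)=t(a)+\sum_{i\in v}B(i,a),
\end{equation}
where $t$ and $B$ take values in an abelian group. The colorings in~\cite{MS} have $B(i,a)$ independent of $a$, and our gain comes from dropping this restriction. Call two directions $a,c$ \emph{twins} if $B(a,i)=B(c,i)$ and $B(i,a)=B(i,c)$ for all $i\in[n]$. We will often use the following two facts.
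\begin{itemize}
\item[(P)] If $a,i,i'\notin v$ are distinct, then $\phi(v+i,a)-\phi(v+i',a)=B(i,a)-B(i',a)$.
\item[(T)] If two edges in twin directions $a,c$ have the same bottom or the same top, then their $\phi$-values differ by $t(a)-t(c)$.
\end{itemize}
Both are immediate from (\ref{affine}). For a common top $w$ in (T), note that $\phi(w-a,a)=t(a)+\sum_{i\in w}B(i,a)-B(a,a)$ and that $B(a,a)=B(c,c)$.

\section{Proof of Theorem \ref{eight}}

We first recall Chung's argument, which will be needed again later. Let $G$ be a spanning subgraph of $Q_n$ with average degree $d$. The \emph{link} $L_x$ of a vertex $x$ is the graph on $[n]$ in which $ab$ is an edge if $x+a,\ x+a+b,\ x+b$ is a path of $G$. Every path of length two in $G$ is recorded in exactly one link, so by convexity
\begin{equation}\label{links}
\sum_x e(L_x)\ge 2^n\binom d2 .
\end{equation}
A subgraph $F$ of $L_x$ yields a copy in $G$ of $F$ with every edge subdivided once. Its vertices are $x+a$ for $a\in V(F)$ and $x+a+b$ for $ab\in E(F)$.

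If $G$ has no $C_8$, then no link contains $C_4$. Hence $e(L_x)\le(\frac12+o(1))n^{3/2}$ by~\cite{KST}, and $d\le(1+o(1))n^{3/4}$. This is the upper bound on $\ex(Q_n,C_8)$. In view of (\ref{ramsey}), it remains to color $Q_n$ with $(2+o(1))n^{1/4}$ colors and no monochromatic $C_8$.

\medskip
{\bf Construction 1.} Let $p$ be the least odd prime with $p^4\ge n$, so that $p=(1+o(1))n^{1/4}$. Fix a non-square $\nu\in\F_p$, and for $x,y\in\F_p^2$ put
$$\beta(x,y)=(x_1y_1-\nu x_2y_2)+(x_1y_2-x_2y_1).$$
Label the directions with distinct triples $(x_a,s_a,t_a)\in\F_p^2\times\F_p\times\F_p$, and define $\phi$ by (\ref{affine}) with
$$t(a)=t_a,\qquad B(i,a)=s_i+\beta(x_i,x_a).$$
The color of $(v,a)$ is $(|v|\bmod 2,\ \phi(v,a))$. \qed
\medskip

There are $2p$ colors. The property of the bilinear form $\beta$ that we need is
\begin{equation}\label{aniso}
\beta(h,h')=\beta(h',h)=0\quad\Longrightarrow\quad h=0\ \text{ or }\ h'=0.
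\end{equation}
To see this, note that both brackets in the definition of $\beta(h,h')$ must vanish, since one is symmetric and the other is antisymmetric. If $h,h'\ne0$, the second bracket makes $h'$ a nonzero multiple of $h$. The first then gives $h_1^2=\nu h_2^2$, which is impossible.

Incident edges lie on equal or consecutive levels, so a monochromatic cycle lies on a single level. Such 8-cycles are easy to list.

\begin{lem}\label{types}
If an $8$-cycle lies on one level, then there are distinct directions $a,b,c,d$ for which one of the following holds.
\begin{itemize}
\item[(i)] Its bottom vertices, in cyclic order, are $u+a,u+b,u+c,u+d$ for some $u$ that contains none of $a,b,c,d$.
\item[(ii)] Its top vertices, in cyclic order, are $w-a,w-b,w-c,w-d$ for some $w$.
\end{itemize}
\end{lem}

\begin{proof}
Let $v_1,v_2,v_3,v_4$ be the bottom vertices in order. The top vertices $v_i\cup v_{i+1}$ are distinct, and $|v_1\triangle v_3|$ is $2$ or $4$. Put $u=v_1\cap v_3$.

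Suppose $v_1=u+a$ and $v_3=u+c$. A set of the same size at distance two from both either contains $u$ or is contained in $u+a+c$. The second option for $v_2$ would give $v_1\cup v_2=v_2\cup v_3$. So $v_2$ contains $u$, as does $v_4$, and (i) holds.

Otherwise $v_1=u+a+b$ and $v_3=u+c+d$. Each of $v_2,v_4$ is obtained from $u$ by adding one of $a,b$ and one of $c,d$. If they made the same choice from $\{a,b\}$, then $v_2\cup v_3=v_3\cup v_4$. Likewise they make different choices from $\{c,d\}$. So the top vertices are obtained from $w=u+a+b+c+d$ by deleting each of $a,b,c,d$ in turn, and (ii) holds after renaming.
\end{proof}

Suppose now that such a cycle is monochromatic. In both cases of Lemma~\ref{types} it has two edges in each of the directions $a,b,c,d$. The bottoms of the two edges in direction $a$ differ by exchanging $b$ and $d$, and the same holds for direction $c$. For directions $b$ and $d$, the bottoms differ by exchanging $a$ and $c$. By (P),
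\begin{align*}
B(b,a)&=B(d,a), & B(b,c)&=B(d,c),\\
B(a,b)&=B(c,b), & B(a,d)&=B(c,d).
\end{align*}
Let $h=x_a-x_c$ and $h'=x_b-x_d$. Subtracting the equations in the first row gives $\beta(h',h)=0$, and the second row gives $\beta(h,h')=0$. By (\ref{aniso}) and symmetry, we may assume that $x_a=x_c$. Now $B(a,b)=B(c,b)$ gives $s_a=s_c$, so $a$ and $c$ are twins.

The cycle has edges in directions $a$ and $c$ with the common bottom $u+b$ in case (i), and with the common top $w-b$ in case (ii). By (T) we get $t_a=t_c$. Thus $a$ and $c$ have the same label, a contradiction. \qed

\section{Proof of Theorem \ref{odd}}

As in F\"uredi and \"Ozkahya~\cite{FO2}, we obtain $C_k$ by gluing two cycles of length divisible by four along an edge. The difficulty is to keep the two cycles otherwise disjoint. We will see that for cycles coming from links it is enough to control two directions. We need the following classical result.

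\begin{thm}\label{fs}{\bf (Faudree--Simonovits \cite{FS})}
For fixed $j,t\ge2$, a graph on $n$ vertices with no copy of $\Theta_{j,t}$ has $O(n^{1+1/j})$ edges.
\end{thm}

Write $(k+2)/4=j+j'$, so that $2\le j\le j'$ and $k=4j+4j'-2$. Let $G\subset Q_n$ have average degree $d\ge Kn^{1/2+1/(2j)}$, where $K$ is large in terms of $k$.

Let $w$ be a vertex and let $a\ne b$ be directions with $w+a$ and $w+b$ both adjacent to $w$ in $G$. Then $ab$ is an edge of $L=L_{w+a+b}$. Call the ordered triple $(w,a,b)$ \emph{good} if
\begin{itemize}
\item[(i)] $ab$ lies on a cycle of length $2j'$ in $L$, and
\item[(ii)] for every set $S$ of $2j'$ directions, $ab$ lies on a cycle of length $2j$ in $L$ in which the neighbor of $a$ other than $b$ is not in $S$.
\end{itemize}

Fix a link $L_x$. Its edges that fail (i) form a graph with no $C_{2j'}$. Its edges that fail (ii) in both orders form a graph with no $\Theta_{j,2j'+2}$. Indeed, if $a$ is an end of the paths in such a theta graph and $ab$ is one of its edges, then (ii) holds: one of the other $2j'+1$ neighbors of $a$ lies outside $S$, and its path closes the required cycle. By Theorem~\ref{fs}, all but $O(n^{1+1/j})$ edges of $L_x$ give a good triple in at least one order. By (\ref{links}), the number of good triples is at least
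$$2^n\left(\binom d2-O(n^{1+1/j})\right)>2j'\,n2^n.$$
Hence there is a pair $(w,b)$ for which $(w,a,b)$ is good for more than $2j'$ directions $a$.

Apply (i) to one of these triples, and let $S\ni b$ be the vertex set of the resulting cycle in the link. This gives a cycle $C'$ of length $4j'$ in $G$ through the edge from $w$ to $w+b$. Its vertices differ from $w$ only in coordinates from $S$.

Next choose a good triple $(w,a,b)$ with $a\notin S$. By (ii), the link of $x=w+a+b$ has a cycle of length $2j$ containing a path $e,a,b$ with $e\notin S$. This gives a cycle $C$ of length $4j$ in $G$, again through the edge from $w$ to $w+b$. The only vertices of $C$ that agree with $w$ in coordinate $a$ are
$$x+a+b=w,\qquad x+a=w+b,\qquad x+a+e=w+b+e.$$
The last of these differs from $w$ in coordinate $e$. Since $a,e\notin S$, the cycles $C$ and $C'$ have only the vertices $w$ and $w+b$ in common. Deleting their common edge leaves a cycle of length $4j+4j'-2=k$. \qed

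\section{Proof of Theorem \ref{theta}}

Write $\ell=2j$. If $G\subset Q_n$ has no $\Theta_{\ell,t}$, then no link contains $\Theta_{j,t}$. By (\ref{links}) and Theorem~\ref{fs}, $G$ has $O(n^{1/2+1/\ell}2^n)$ edges. By (\ref{ramsey}), it remains to find a coloring with $O(n^{1/2-1/\ell})$ colors and no monochromatic $\Theta_{\ell,t}$, for some $t=t(\ell)$.

We use the random polynomial method of Bukh~\cite{Bu}, which Conlon~\cite{C2} applied to theta graphs in $K_n$. The cube has far too many vertices for the union bound in that method. We get around this by letting the color depend on a vertex only through a bounded number of power sums. The algebraic input is the following standard consequence of the Lang--Weil bound.

\begin{lem}\label{lw}
For all $N,d$ there is a $K$ with the following property. Let $p>K$ be prime, and let $W\subset\F_p^N$ be the common zero set of some polynomials of degree at most $d$. Then $W$ is a union of at most $K$ sets $U$, each of which satisfies:
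\begin{itemize}
\item[(i)] $|U|=1$ or $|U|\ge p/2$;
\item[(ii)] a polynomial of degree at most $d$ that does not vanish on all of $U$ has at most $K|U|/p$ zeros in $U$.
\end{itemize}
\end{lem}

\begin{proof}
Split the variety into its absolutely irreducible components. A component that is not defined over $\F_p$ has the same $\F_p$-points as the intersection of its Galois conjugates. That intersection is defined over $\F_p$ and has smaller dimension, and we repeat the process with it. By B\'ezout's inequality we end with a bounded number of absolutely irreducible varieties of bounded degree, all defined over $\F_p$.

By~\cite{LW}, such a variety of dimension $e$ has $(1+O(p^{-1/2}))p^e$ points over $\F_p$, and exactly one if $e=0$. A polynomial as in (ii) cuts out a subvariety of bounded degree and smaller dimension, which has $O(p^{e-1})$ points.
\end{proof}

{\bf Construction 2.} Let $n$ be large and let $p$ be the least prime with $p^\ell\ge n$. Identify the directions with distinct points of $\F_p^\ell$. For $a\in\F_p^\ell$, let $m(a)\in\F_p^D$ list the values at $a$ of all monomials of degree at most $2\ell$, and put $\sigma(v)=\sum_{i\in v}m(i)$. Let $M=2D+j$. Choose a polynomial map $P:\F_p^D\times\F_p^\ell\to\F_p^{j-1}$ of degree at most $\ell M$ uniformly at random. The color of $(v,a)$ is $(|v|\bmod2,\ P(\sigma(v),a))$. \qed
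\medskip

The number of colors is $2p^{j-1}=O(n^{1/2-1/\ell})$. Given any $r+1$ distinct points, a product of $r$ affine functions can be made to vanish at all of them except a prescribed one. It follows that any $2\ell+1$ of the vectors $m(a)$ are linearly independent, and that the values of $P$ at any $\ell M$ distinct points are independent and uniform.

Fix distinct $\xi,\xi'\in\F_p^D$, a sign $\epsilon$, and $\gamma\in\F_p^{j-1}$. For $(a_1,\dots,a_\ell)\in(\F_p^\ell)^\ell$ set
$$\xi_0=\xi,\qquad \xi_r=\xi_{r-1}+\epsilon(-1)^{r}m(a_r)\quad(1\le r\le\ell).$$
Let $\eta_r=\xi_{r-1}$ if $\epsilon(-1)^r=1$, and $\eta_r=\xi_r$ otherwise. Let $W$ be the set of tuples with $\xi_\ell=\xi'$ and $P(\eta_r,a_r)=\gamma$ for all $r$. Call a tuple a \emph{path} if $\xi_0,\dots,\xi_\ell$ are distinct, and call two paths \emph{disjoint} if they share only the values $\xi$ and $\xi'$. Let $Z$ be the number of sequences of $M$ pairwise disjoint paths in $W$.

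We claim that $\mathbb{E}Z=O(1)$. By linear independence, all tuples with $\xi_\ell=\xi'$ have the same formal signed sum of $a_1,\dots,a_\ell$. This sum is nonzero and the signs alternate, so at least two terms survive cancellation. Thus at most $j-1$ cancelling pairs are free, and there are $O(p^{\ell(j-1)})$ such tuples.

The point $(\eta_r,a_r)$ determines the pair $\{\xi_{r-1},\xi_r\}$. So $M$ disjoint paths involve $\ell M$ distinct arguments of $P$, and they all lie in $W$ with probability $p^{-(j-1)\ell M}$. The claim follows. There are at most $2p^{M-1}$ choices of $(\xi,\xi',\epsilon,\gamma)$. By Markov's inequality we may therefore fix $P$ so that $Z<(p/4)^M$ for all of them.

Take $K$ from Lemma~\ref{lw} with $N=\ell^2$ and $d=2\ell^2M$, and let $t=K+1$. A monochromatic $\Theta_{\ell,t}$ lies on one level. Its vertices are within distance $\ell$ of each other, so they have distinct values of $\sigma$. It therefore gives $t$ pairwise disjoint paths in some $W$. Two of these lie in the same set $U$ of Lemma~\ref{lw}, and so $|U|\ge p/2$.

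On $U$, no difference $\xi_r-\xi_{r'}$ with $r\ne r'$ vanishes identically, and no $\xi_r$ with $0<r<\ell$ is constant. By part (ii) of the lemma, all but $O(|U|/p)$ tuples of $U$ are paths that are disjoint from any given $M$ paths. Choosing paths one at a time gives $Z\ge(p/4)^M$, a contradiction. \qed

\section{Proof of Theorem \ref{six}}

We begin with the lower bound. Take a coloring with $m$ colors in which every 6-cycle has at least $q$ colors. By convexity, each vertex is the center of at least $\frac n2(\frac nm-1)$ monochromatic paths of length two. Each such path is completed to a 4-cycle by two further edges, so some edge $e$ plays this role for at least $2(\frac nm-1)$ paths. Hence at least $\frac nm-1$ of the paths of length three joining the ends of $e$ use at most two colors.

Any two of these paths form a 6-cycle. If $q=5$ there is at most one of them. If $q=4$ their color sets are disjoint, and if $q=3$ their color sets are distinct. In each case $\frac nm-1\le m^{5-q}$, so $m\ge(n/2)^{1/(6-q)}$.

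The upper bound for $q=5$ is (\ref{lll}). For $q=3,4$ the color of $(v,a)$ will be
$$\big(|v|\bmod3,\ \phi(v,a),\ \pi(v,a)\big),$$
where $\phi$ is as in (\ref{affine}) and $\pi(v,a)$ is the parity of $|\{i\in v:i<a\}|$. Prefix counts of this kind appear in \cite{Cd,HSZ}.

A 6-cycle lies in a 3-dimensional subcube and misses one even and one odd vertex of it. Different levels of the subcube get different colors. Let $u$ be its lowest vertex, and write $i\to j$ for the edge $(u+i,j)$. With a suitable naming $a,b,c$ of the three directions, the cycle has one of the following shapes.
\begin{itemize}
\item[(I)] The six edges $i\to j$. Here we take $a<b<c$. Then $\pi$ differs on the two edges in direction $b$, and agrees on the two edges in each other direction.
\item[(II)] Two edges $e_a,e_b$ in directions $a,b$ that meet at the lowest or the highest vertex, their translates $e'_a,e'_b$ in direction $c$, and the edges $a\to c$ and $b\to c$. The last four edges lie on the middle level, and
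$$\phi(e_a')-\phi(e_b')=\phi(e_a)-\phi(e_b)\pm\big(B(c,a)-B(c,b)\big).$$
\item[(III)] Two increasing paths from the lowest vertex to the highest. They use the directions in the orders $abc$ and $cba$, or in the orders $abc$ and $bca$.
\end{itemize}

{\bf Construction 3} ($q=3$). Let $N=\lceil n^{1/3}\rceil$, and label the directions with distinct triples $(x_a,y_a,t_a)\in\Z_N^3$. Working in $\Z_N\times\Z_2$, put
$$t(a)=(t_a,0),\qquad B(i,a)=\begin{cases}(x_i+y_a,\,0)&\text{if }x_i\ne x_a,\\ (y_i,\,1)&\text{if }x_i=x_a.\end{cases}\qquad\qed$$

There are $12N$ colors. Directions with the same $(x,y)$ are twins and have different values of $t$. Cycles of shape (III) meet three levels, so they have at least three colors.

Suppose a cycle of shape (II) has only two colors. Then $\phi(e_a)=\phi(e_b)$, $B(a,c)=B(b,c)$ and $B(c,a)=B(c,b)$. The second equation shows that $x_c$ equals both or neither of $x_a,x_b$. In either case the last two equations give $(x_a,y_a)=(x_b,y_b)$, which contradicts (T).

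Suppose a cycle of shape (I) has only two colors. These are distinguished by $\pi$, so (P) gives $B(b,a)=B(c,a)$ and $B(a,c)=B(b,c)$. If $x_b\ne x_a$, the first equation gives $x_c=x_b$, and then the second fails. So $x_a=x_b=x_c$, and the two equations give $y_a=y_b=y_c$. Now $a,b,c$ are twins, and $\phi$ takes three values on the cycle, a contradiction.

\medskip
{\bf Construction 4} ($q=4$). Let $n\ge5$ and let $F$ be the smallest field of characteristic two with $|F|^2\ge n$. Fix $\mu\in F\setminus\{0,1\}$, and label the directions with distinct pairs $(y_a,t_a)\in F^2$. Working in $F\times\Z_2$, put
$$t(a)=(t_a,0),\qquad B(i,a)=\begin{cases}(y_i+\mu y_a,\,0)&\text{if }y_i\ne y_a,\\ (y_i+\mu y_a,\,1)&\text{if }y_i=y_a.\end{cases}\qquad\qed$$

There are $12|F|\le24\sqrt n$ colors. Two directions are twins exactly when they have the same $y$. Put $g_i=\phi(u,i)$. For twins $i,i'$, the values $g_i,g_{i'}$ differ in the first coordinate and agree in the second.

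\emph{Shape (I).} Suppose no two of the directions are twins, and record only the first coordinate of $\phi$ together with $\pi$. The pairs of edges in directions $a,b,c$ then have the differences
$$(y_b+y_c,0),\qquad(y_a+y_c,1),\qquad(y_a+y_b,0).$$
These are distinct and nonzero. If only three values occurred, the three pairs would form a triangle and the differences would sum to zero. But their sum is $(0,1)$.

Suppose $i,i'$ are twins and the third direction $l$ is not their twin. By (T), the edges $i\to i'$ and $i'\to i$ have different colors, as do $l\to i$ and $l\to i'$. The second coordinate of $\phi$ separates the first pair from the second, so there are four colors. If all three directions are twins, then $\phi$ takes a different value in each direction, and $\pi$ separates the two edges in direction $b$.

\emph{Shape (II).} If $a,b$ are twins, then (T) gives two colors on $e_a,e_b$ and two more on $e_a',e_b'$. Otherwise the first coordinates of $\phi$ on $a\to c$ and $b\to c$ differ by $y_a+y_b\ne0$, and we are done unless $\phi(e_a)=\phi(e_b)$. In that case the first coordinates on $e_a'$ and $e_b'$ differ by $\mu(y_a+y_b)$, which is neither $0$ nor $y_a+y_b$. So the middle level has at least three colors.

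\emph{Shape (III).} We must show that the two paths differ in color on some level. For the orders $abc$ and $cba$, agreement on the middle level makes $a,c$ twins, and then $g_a\ne g_c$. For the orders $abc$ and $bca$, agreement on all three levels means that
\begin{align*}
g_a&=g_b,\\
g_b+B(a,b)&=g_c+B(b,c),\\
g_c+B(a,c)+B(b,c)&=g_a+B(b,a)+B(c,a).
\end{align*}
Adding these gives $(1+\mu)(y_b+y_c)=0$, so $b,c$ are twins. The first equation shows that $a,b$ are not twins. Then the second equation fails in its second coordinate. \qed

\section{Proof of Theorem \ref{rainbow}}

The idea is to reveal the direction of an edge one digit at a time, masking each digit with a checksum of the coordinates that have already been excluded.

\medskip
{\bf Construction 5.} Let $N=\lceil\log_2n\rceil$, and let $L$ be least with $r=L(L+1)/2-N\ge0$. Then $r<L<\sqrt{2\log_2n}+1$. Put $s_j=L-j$ for $1\le j\le r$, and $s_j=L-j+1$ for $r<j\le L+1$. Thus $s_1+\dots+s_L=N$, $s_{L+1}=0$ and $s_{j-1}\le s_j+1$.

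Label the directions with distinct words $a=(a_1,\dots,a_L)$, where $a_j\in\F_2^{s_j}$. For $i\ne a$, let $d(i,a)$ be the least $j$ with $i_j\ne a_j$. For $1\le j\le L+1$, define $\phi_j$ by (\ref{affine}) in the group $\F_2^{s_j}\times\F_2$, with $t_j(a)=(a_j,0)$ and
$$B_j(i,a)=\begin{cases} i_{j-1}\ \text{(padded with zeros)}&\text{if }d(i,a)<j,\\ 0&\text{if }d(i,a)=j,\\ (0,1)&\text{if }d(i,a)>j.\end{cases}$$
Here $a_{L+1}$ is the empty word, and $B_j(a,a)$ is never used. The color of $(v,a)$ is $(|v|\bmod 3,\ \phi_1(v,a),\dots,\phi_{L+1}(v,a))$. \qed
\medskip

The number of colors is $3\cdot2^{N+L+1}\le24\,n\,2^{\sqrt{2\log_2n}}$. It suffices to show that distinct edges $(v,a)$ and $(v',b)$ on the same level of a 3-dimensional subcube have different colors.

Suppose first that $a=b$. Then $v\triangle v'=\{i,i'\}$, and we may assume that $j=d(i,a)\le d(i',a)$. If the inequality is strict, then $\phi_j$ differs by $(0,1)$ on the two edges. Otherwise $i$ and $i'$ agree before position $j$, so $i_l\ne i'_l$ for some $l\ge j$. Then $\phi_{l+1}$ differs by $i_l+i'_l\ne0$.

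Now suppose that $a\ne b$. Let $j=d(a,b)$ and let $c$ be the third direction of the subcube, so that $v\triangle v'\subset\{a,b,c\}$. The conditions $d(i,a)<j$ and $d(i,b)<j$ define the same set of directions $i$, and this set contains neither $a$ nor $b$. If $v$ and $v'$ agree on this set, then the $\F_2^{s_j}$-components of $\phi_j$ differ by $a_j+b_j\ne0$.

Otherwise $c\in v\triangle v'$ and $l=d(c,a)<j$. Since $|v|=|v'|$, exactly one of $b\in v$ and $a\in v'$ holds. We have $t_l(a)=t_l(b)$, and $B_l(i,a)=B_l(i,b)$ for all $i\ne a,b$. Moreover $B_l(c,a)=0$ and $B_l(a,b)=B_l(b,a)=(0,1)$. Hence $\phi_l$ differs by $(0,1)$ on the two edges. \qed

\section{Concluding Remarks}

The color classes of Construction 1 contain no $C_4$, since no level does. Intersect the largest class with the images, under independent random automorphisms of $Q_n$, of the dense $C_6$-free and $C_{10}$-free subgraphs of \cite{Cd,GM}. In expectation a constant proportion of its edges remain. So the largest subgraph of $Q_n$ with girth at least $12$ also has $\Theta(n^{3/4}2^n)$ edges.

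Theorems~\ref{eight} and~\ref{theta} suggest that Chung's bound is sharp in the next case as well, where the links should come from generalized quadrangles.

\begin{conj}
$\ex(Q_n,C_{12})=\Theta(n^{2/3}2^n)$.
\end{conj}

The obstacle is that Lemma~\ref{types} has no direct analogue, since a level contains many 12-cycles that do not come from a link. We also do not know whether Theorem~\ref{odd} is sharp for $k=14$, or whether $f(Q_n,C_6,6)/n$ tends to infinity.

\begin{thebibliography}{99}

\bibitem{B} F. A. Behrend, On sets of integers which contain no three terms in arithmetical progression, \emph{Proc. Nat. Acad. Sci. U.S.A.} 32 (1946), 331--332.

\bibitem{Bu} B. Bukh, Random algebraic construction of extremal graphs, \emph{Bull. London Math. Soc.} 47 (2015), 939--945.

\bibitem{Ch} F. R. K. Chung, Subgraphs of a hypercube containing no small even cycles, \emph{J. Graph Theory} 16 (1992), 273--286.

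\bibitem{Cd} M. Conder, Hexagon-free subgraphs of hypercubes, \emph{J. Graph Theory} 17 (1993), 477--479.

\bibitem{C1} D. Conlon, An extremal theorem in the hypercube, \emph{Electron. J. Combin.} 17 (2010), R111.

\bibitem{C2} D. Conlon, Graphs with few paths of prescribed length between any two vertices, \emph{Bull. London Math. Soc.} 51 (2019), 1015--1021.

\bibitem{EHPS} C. Elsholtz, Z. Hunter, L. Proske and L. Sauermann, Improving Behrend's construction: Sets without arithmetic progressions in integers and over finite fields, arXiv:2406.12290.

\bibitem{Er} P. Erd\H os, On some problems in graph theory, combinatorial analysis and combinatorial number theory, in \emph{Graph Theory and Combinatorics}, Academic Press, 1984, 1--17.

\bibitem{FGLS} R. J. Faudree, A. Gy\'arf\'as, L. Lesniak and R. H. Schelp, Rainbow coloring the cube, \emph{J. Graph Theory} 17 (1993), 607--612.

\bibitem{FS} R. J. Faudree and M. Simonovits, On a class of degenerate extremal graph problems, \emph{Combinatorica} 3 (1983), 83--93.

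\bibitem{FO1} Z. F\"uredi and L. \"Ozkahya, On 14-cycle-free subgraphs of the hypercube, \emph{Combin. Probab. Comput.} 18 (2009), 725--729.

\bibitem{FO2} Z. F\"uredi and L. \"Ozkahya, On even-cycle-free subgraphs of the hypercube, \emph{J. Combin. Theory Ser. A} 118 (2011), 1816--1819.

\bibitem{GM} A. Grebennikov and J. P. Marciano, $C_{10}$ has positive Tur\'an density in the hypercube, \emph{J. Graph Theory} (2025).

\bibitem{HSZ} E. Heath, C. Schwieder and S. Zerbib, Generalized Ramsey numbers in the hypercube, arXiv:2601.15451.

\bibitem{KST} T. K\H ov\'ari, V. T. S\'os and P. Tur\'an, On a problem of K. Zarankiewicz, \emph{Colloq. Math.} 3 (1954), 50--57.

\bibitem{LW} S. Lang and A. Weil, Number of points of varieties in finite fields, \emph{Amer. J. Math.} 76 (1954), 819--827.

\bibitem{MS} D. Mubayi and R. Stading, Coloring the cube with rainbow cycles, \emph{Electron. J. Combin.} 20 (2013); arXiv:1212.1646.

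\bibitem{T} I. Tomon, Robust (rainbow) subdivisions and simplicial cycles, \emph{Advances in Combinatorics} (2024).

\end{thebibliography}

\end{document}
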